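\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,fullpage,hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{conj}{Conjecture}

\newcommand{\nc}{\newcommand}
\nc{\on}{\operatorname}
\nc{\bC}{\mathbb{C}} \nc{\bQ}{\mathbb{Q}} \nc{\bZ}{\mathbb{Z}}
\nc{\bV}{\mathbb{V}} \nc{\bF}{\mathbb{F}} \nc{\bD}{\mathbb{D}} \nc{\bL}{\mathbb{L}}
\nc{\cA}{\mathcal{A}} \nc{\cC}{\mathcal{C}} \nc{\cD}{\mathcal{D}} \nc{\cF}{\mathcal{F}}
\nc{\cH}{\mathcal{H}} \nc{\cK}{\mathcal{K}} \nc{\cN}{\mathcal{N}} \nc{\cO}{\mathcal{O}}
\nc{\cP}{\mathcal{P}} \nc{\cS}{\mathcal{S}} \nc{\cW}{\mathcal{W}} \nc{\cZ}{\mathcal{Z}}
\nc{\fg}{\mathfrak{g}} \nc{\fh}{\mathfrak{h}} \nc{\fj}{\mathfrak{j}} \nc{\fk}{\mathfrak{k}}
\nc{\fl}{\mathfrak{l}} \nc{\fn}{\mathfrak{n}} \nc{\fq}{\mathfrak{q}} \nc{\fw}{\mathfrak{w}}
\nc{\fI}{\mathfrak{i}}
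\nc{\hfg}{\widehat{\fg}} \nc{\hfh}{\widehat{\fh}}
\nc{\GL}{\mathrm{GL}} \nc{\Whit}{\on{Whit}} \nc{\Hom}{\on{Hom}} \nc{\End}{\on{End}}
\nc{\Fun}{\on{Fun}} \nc{\Ind}{\on{Ind}} \nc{\gr}{\on{gr}} \nc{\KL}{\mathrm{KL}}
\nc{\Rep}{\mathbf{Rep}} \nc{\pd}{\mathrm{pd}} \nc{\md}{\text{-}\mathrm{mod}}
\nc{\one}{\mathbf{1}} \nc{\ck}{\check{\kappa}}
\nc{\llp}{(\!(} \nc{\rrp}{)\!)} \nc{\llb}{[\![} \nc{\rrb}{]\!]}

\begin{document}

\title{Local quantum geometric Langlands correspondence for $\GL_N$ at irrational level}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{22E57, 17B67, 17B69, 22E67}
\keywords{Local geometric Langlands, Moy--Prasad theory, Whittaker categories, $W$-algebras, factorisation modules}

\begin{abstract}
The local quantum geometric Langlands conjecture predicts a duality between categorical representations of loop groups, which exchanges Whittaker sheaves and Kac--Moody modules. We construct this duality for $\GL_N$ at every irrational level, with no bound on the depth, on the $2$-category of limits of dualisable representations. As a consequence, the bi-Whittaker category at level $\kappa$ is monoidally equivalent to the category of affine Harish-Chandra bimodules at level $-1/\kappa$. The functor is given by a vertex algebra of Creutzig and Gaiotto, and we invert it using the coset construction of $W$-algebras. Moy--Prasad theory supplies the homological finiteness needed to pass from vertex algebras to categories.
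\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

In the local geometric Langlands programme of Frenkel and Gaitsgory \cite{FG}, smooth representations of a $p$-adic group are replaced by categories on which a loop group acts. Chen and Kamgarpour \cite{CK} proposed to test the wildly ramified part of this programme on a numerical invariant, the Moy--Prasad depth. Their conjecture has since been proved by Yang \cite{Y}. The question behind that test is whether a correspondence exists in positive depth at all. In this paper, we construct one for $\GL_N$. We work with the quantum deformation of the programme, in which the critical level is replaced by an irrational one.

\subsection{Categorical representations}\label{ss:conv}
Throughout, $G=\GL_N$ over $\bC$ and $\fg=\mathfrak{gl}_N$. We write $LG=G\llp t\rrp$ and $L^+G=G\llb t\rrb$, and $K_n\subset L^+G$ denotes the $n$th congruence subgroup, $n\geq1$. By \emph{level $\kappa$} we mean the form $\kappa\on{tr}(XY)-\frac12\mathrm{Kil}(X,Y)$, so the critical level is $\kappa=0$. The level is \emph{irrational} if $\kappa\in\bC\setminus\bQ$.

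DG categories are presentable and functors between them are continuous. Since free fermions will appear, we take all categories to be linear over super vector spaces; an ordinary category is tacitly tensored with these.

Let $\cA_\kappa$ be the monoidal category of twisted D-modules on $LG$ and let $\Rep_\kappa$ be the $2$-category of its module categories. It has two distinguished objects:
\begin{itemize}
\item $\cK_\kappa$, the renormalised derived category of smooth $\hfg_\kappa$-modules;
\item $\cW_\kappa$, the category of twisted D-modules on $LG$ satisfying the Whittaker condition on the right.
\end{itemize}
We use the following facts from \cite{R1,R2,GLC}. If $\cC$ and $\cC'$ have opposite levels, then the invariants $(\cC\otimes\cC')^{LG}$ are defined and agree with the coinvariants. Taking invariants therefore commutes with limits, colimits and tensor products, and preserves dualisability. One has
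\begin{equation}\label{eq:corep}
\Fun_{LG}(\cW_\kappa,\cC)=(\cW_{-\kappa}\otimes\cC)^{LG}=\Whit(\cC),\qquad
\Fun_{LG}(\cK_\kappa,\cC)=(\cK_{-\kappa}\otimes\cC)^{LG}.
\end{equation}
Finally, the graded determinant extension of $LG$ identifies $\Rep_\kappa$ with $\Rep_{\kappa+1}$. This identification takes $\cW_\kappa$ to $\cW_{\kappa+1}$, and we use it without comment.

\subsection{Main conjecture}
The group $\GL_N$ is its own Langlands dual. For this group, the local quantum Langlands conjecture of Gaitsgory \cite{G2} takes the following form.

\begin{conj}
Let $\kappa\neq0$ and $\ck=-1/\kappa$. There is an equivalence $\Rep_\kappa\simeq\Rep_{\ck}$ sending $\cW_\kappa$ to $\cK_{\ck}$ and $\cK_\kappa$ to $\cW_{\ck}$.
\end{conj}

As $\kappa\to0$, the right side degenerates to categories over the stack of local systems on the punctured disk, and $\cW_{\ck}$ degenerates to sheaves on opers. This limit is the setting of \cite{FG,CK}.

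The published results known to us concern tori, or else the unramified and tamely ramified parts of the conjecture. The latter include the fundamental local equivalences of \cite{G1,CDR} and the comparison of affine Hecke categories in \cite{DLYZ}. In arbitrary depth, Raskin's theorem \cite{R1} together with Feigin--Frenkel duality gives the predicted equivalence $\Whit(\cK_\kappa)\simeq\Whit(\cK_{1/\kappa})$. The unramified global conjecture at irrational level is treated in \cite{OAI}.

\subsection{Main results}
Let $\Rep^\pd_\kappa\subset\Rep_\kappa$ be the smallest full subcategory which is closed under limits and contains every representation whose underlying DG category is dualisable. We call its objects \emph{pro-dualisable}. Every compactly generated representation is pro-dualisable. This covers $\cA_\kappa$, $\cK_\kappa$, $\cW_\kappa$ and twisted D-modules on $LG/K$ for any Moy--Prasad subgroup $K$ of positive depth.

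\begin{thm}\label{t:main}
Let $\kappa$ be irrational and $\ck=-1/\kappa$. There is an equivalence of $2$-categories
\[
\bL:\Rep_\kappa^\pd\xrightarrow{\ \sim\ }\Rep_{\ck}^\pd
\]
such that $\bL(\cW_\kappa)\simeq\cK_{\ck}$ and $\bL(\cK_\kappa)\simeq\cW_{\ck}$.
\end{thm}

The category $\End_{LG}(\cW_\kappa)$ is the \emph{bi-Whittaker category} of the loop group, and $\End_{LG}(\cK_{\ck})$ is the category of \emph{affine Harish-Chandra bimodules}. The following consequence involves neither pro-dualisability nor super vector spaces.

\begin{cor}\label{c:monoidal}
For irrational $\kappa$, there is an equivalence $\End_{LG}(\cW_\kappa)\simeq\End_{LG}(\cK_{\ck})$ of ordinary monoidal DG categories.
\end{cor}

\subsection{Idea of the proof}
Suppose $1/a+1/b=1$. Creutzig and Gaiotto \cite{CG} predicted that a vertex superalgebra of the form
\[
A=\bigoplus_\lambda\bV^a_\lambda\otimes\bV^b_\lambda
\]
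should serve as a kernel for the duality. Here $\bV^a_\lambda$ is the Weyl module of level $a$. Such algebras were constructed by Moriwaki \cite{Mo}, and identities for their convolutions appear in \cite{FGa,CLNS}. These identities do not by themselves say that the module category of $A$ is invertible, because Hamiltonian reduction of vertex algebras need not compute the reduction of their module categories.

The two reductions do agree when one of the factors is a Whittaker category. We therefore look for an inverse of $A$ which is an algebra $R$ in Whittaker sheaves, tensored with Kac--Moody modules. Both $A$ and $R$ come from the coset construction of Arakawa, Creutzig and Linshaw \cite{ACL}, applied at two different levels. We show in \S\ref{s:kernel} that their composite is the algebra of chiral differential operators on $G$, tensored with free fermions. This composite represents the identity functor, up to an automorphism of $G$. Thus $A$ has a right inverse. As $A$ is symmetric in $a$ and $b$, it also has a left inverse.

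The formalism of kernels is set up in \S\ref{s:fact}. It produces left completions of the categories we care about. In \S\ref{s:MP}, we use Moy--Prasad theory to show that at irrational level these categories are already left complete.

\subsection{What remains open}
We do not know whether $\bL$ preserves dualisability, or whether it is an equivalence on all of $\Rep_\kappa$. We prove nothing about other groups, or about rational levels such as the critical one. Irrationality is essential in both \S\ref{s:MP} and \S\ref{s:kernel}.

\section{Moy--Prasad theory at irrational level}\label{s:MP}

\subsection{Overview}
An object $P$ of a category $\cC$ with a t-structure has \emph{finite cohomological dimension} if, for some $d$, the functor $\Hom(P,-)$ sends $\cC^{\leq0}$ to complexes in degrees $\leq d$. The goal of this section is the following result.

\begin{thm}\label{t:complete}
Let $\kappa$ be irrational.
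\begin{enumerate}
\item[(i)] Let $U\subset LG$ be a pro-unipotent subgroup containing some $K_n$, and let $\psi$ be an additive character of $U$. Then $\cK_\kappa^{U,\psi}$ is left complete, and its compact objects have finite cohomological dimension. The same holds for finite tensor products of such categories.
\item[(ii)] The category $\cA_\kappa^{K_n\times K_n}$ is left complete.
\end{enumerate}
\end{thm}

We decompose objects according to types, with uniform bounds, and then examine each type. The decomposition is a categorical version of the refinement of minimal $K$-types \cite{MP,KM,Kim}. Its first step was carried out for categories in \cite{Y}.

\subsection{Types}\label{ss:types}
Let $k\supset\bC$ be an algebraically closed field and put $F=k\llp t\rrp$. The level is a linear combination of determinant extensions. These split uniquely over pro-unipotent subgroups, so the splittings are compatible with conjugation. For $X\in\fg_F$, put $\psi_X(Y)=\on{Res}\on{tr}(XY)\,dt/t$.

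A \emph{datum} consists of a decomposition $F^N=\bigoplus_jF_jv_j$ with $F_j=k\llp t^{1/e_j}\rrp$, real numbers $x_j$, and elements $q_j\in t^{-1/e_j}k[t^{-1/e_j}]$ with $F_j=F(q_j)$. We require any two $q_j$ to be equal or not Galois conjugate. The rule $\deg(t^sv_j)=s+x_j$ defines topological gradings on $F^N$ and $\fg_F$. The associated filtration is a Moy--Prasad filtration. The datum has \emph{size $\leq c$} if the poles of the $q_j$ have order $\leq c$ and the valuation on $F^N$ defined by the grading differs from the standard one by at most $c$.

Let $\Gamma\in\fg_F$ act on $F_jv_j$ by $q_j$. Its homogeneous components $\Gamma_{-\rho}$ are semisimple and commute. Its centraliser $H$ is a product of groups $\GL_m(F_j)$. There is a graded orthogonal decomposition
\[
\fg_F=\fh\oplus\bigoplus_{\rho>0}\fg^\rho,
\]
where the eigenvalues of $\on{ad}\Gamma$ on $\fg^\rho$ have a pole of order exactly $\rho$. The operator $\on{ad}\Gamma_{-\rho}$ is bijective on $\fg^\rho$. Setting $\fg^0=\fh$, we have
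\begin{equation}\label{eq:ultra}
[\fg^\rho,\fg^{\rho'}]\subset\fg^\rho\quad(\rho'<\rho),\qquad
[\fg^\rho,\fg^\rho]\subset\textstyle\bigoplus_{\rho'\leq\rho}\fg^{\rho'}.
\end{equation}
Subscripts will refer to degrees. Suppose $r\geq0$ and all components of $\Gamma$ have degree $<-r$. Put
\[
\fj(x,\Gamma,r)=\fh_{>r}\oplus\bigoplus_{\rho>0}\fg^\rho_{>(\rho+r)/2}.
\]
By \eqref{eq:ultra}, this is a pro-nilpotent Lie algebra on which $\psi_\Gamma$ is a character. Let $J(x,\Gamma,r)$ be its group.

Take $r=0$. The form $\psi_\Gamma([X,Y])$ is symplectic on $\fw_0=\bigoplus_{\rho>0}\fg^\rho_{\rho/2}$. It is preserved by the degree zero subgroup $H_0\subset H$, which is a product of general linear groups $\GL(E_i)$ over $k$. The $H_0$-module $\fw_0$ is a sum of modules $E_i\otimes E_{i'}^*$. No irreducible constituent of these is symplectic, so $\fw_0$ has an $H_0$-stable Lagrangian subspace $\fl$.

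Let $T_0\subset H_0$ be the maximal torus which rescales the $v_j$. Choose a Borel subgroup of $H_0$ containing it. Let $I_H\subset H$ be the corresponding Iwahori subgroup, with Lie algebra $\fI_H$ and nilradical $\fn_H$. Put
\[
\fq_+=\fn_H\oplus\fl\oplus\bigoplus_{\rho>0}\fg^\rho_{>\rho/2},\qquad Q=T_0\ltimes\exp(\fq_+).
\]
A \emph{type} is a pair $(Q,\chi)$, where $\chi$ is a character of the central extension of $\fq=\on{Lie}Q$ which is $1$ on the central element and $\psi_\Gamma$ on $\fq_+$. If the size is bounded, then $Q$ lies in a bounded Schubert variety and contains a congruence subgroup of bounded level on which $\chi$ is trivial.

\subsection{Decomposition into types}
We say that an object is \emph{built from} a class of objects if it lies in the closure of that class under colimits and extensions. For a category $\cC$, we write $\cC_k$ for its extension of scalars, and regard objects of $\cC_k$ as objects of $\cC$.

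\begin{prop}\label{p:devissage}
For every $n$, there is a constant $c$ with the following property. Let $\cC$ be a representation of $LG$ with a compatible t-structure, over an algebraically closed extension of $\bC$. Then every object of $(\cC^{K_n})^{\leq0}$ is built from objects of the categories $(\cC_k^{Q,\chi})^{\leq c}$, where $(Q,\chi)$ runs over types of size $\leq c$ over field extensions $k$.
\end{prop}

\begin{proof}
We use two operations. Each raises cohomological degrees by an amount bounded in terms of the dimension of the group involved.

(a) Let $M$ be a vector group or a torus, and let $S=\on{Sym}(\on{Lie}M)$. The D-module $\delta_1$ has a finite resolution by free $D_M$-modules. The Cousin resolution builds $S$ from algebraically closed fields $k$ placed in degrees $\leq\dim M$. Moreover, $D_M\otimes_Sk$ is a character sheaf over $k$. By convolution, any object of a category with an action of $M$ is built from objects equivariant against characters.

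(b) Let $M$ be reductive. Then $\delta_1$ is a summand of the Springer sheaf, up to a shift. The Cousin filtration on the flag variety builds the Springer sheaf from constant sheaves on maximal unipotent subgroups defined over fields $k$. So any object is built from objects equivariant for such subgroups, cf.\ \cite{BGO}.

We start with $\Gamma=0$, $x=0$ and $r=n-1$, so that $J(x,\Gamma,r)=K_n$.

\emph{Step 1: lowering $r$.} Suppose $r>0$. Let $J=J(x,\Gamma,r)$, and define $\bar J\supset J$ by making the inequalities non-strict. Then $\bar J/J$ is a vector group, and $\psi_\Gamma$ extends to $\bar J$. By (a), we may assume that our object is equivariant for $\bar J$ against the character attached to
\[
\Gamma+\beta+\sum_{\rho>0}\beta^\rho,\qquad\beta\in\fh_{-r},\quad\beta^\rho\in\fg^\rho_{-(\rho+r)/2}.
\]
Let $Y\in\fg^\rho_{(\rho-r)/2}$. By \eqref{eq:ultra}, $\exp Y$ normalises $\bar J$ and $(J,\psi_\Gamma)$. It adds $[Y,\Gamma_{-\rho}]$ to $\beta^\rho$, may change $\beta$, and fixes the other $\beta^{\rho'}$. After conjugating the datum, we may thus assume that all $\beta^\rho$ vanish. This does not change the size, since $Y$ has positive degree.

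Let $\beta=\beta_s+\beta_n$ be the Jordan decomposition. Over a finite extension of $F$, the operator $t^r\beta$ has a constant matrix in a homogeneous basis. Hence $\beta_s$ and $\beta_n$ are homogeneous, and the eigenvalues of $\beta_s$ lie in $kt^{-r}$.

Put $\Gamma'=\Gamma+\beta_s$. The components of $\Gamma'$ generate over $k[t^{\pm1}]$ a product of graded fields $k[t^{\pm1/e}]$. Choose homogeneous bases over these graded fields, adapted to the flag $\ker\beta_n^i$. This gives a datum for $\Gamma'$ with the same grading, in which $\beta_n$ is strictly triangular. Move $x$ to a nearby point $y$ so that $\beta_n$ has degrees $\geq-r+\epsilon$, and put $r'=r-\epsilon/2$. For small $\epsilon>0$, the group $J'=J(y,\Gamma',r')$ lies in $\bar J$, and $\psi_{\beta_n}$ vanishes on it. Our object is therefore $(J',\psi_{\Gamma'})$-equivariant.

\emph{Step 2: termination.} Consider all pairs $(y',r'')$ with $r''\geq0$ for which the formula defining $\fj(y',\Gamma',r'')$ gives $\on{Lie}J'$. They form a polyhedron, cut out by bounds in $\frac1{2N!}\bZ$ on the functions $y'_i-y'_j-r''$ and $y'_i-y'_j-r''/2$. Choose a point of its closure where $r''$ is minimal. Then $r''\in D^{-1}\bZ$ for an integer $D$ depending only on $N$. The group attached to this point lies in $J'$, because $\fj$ is defined by strict inequalities. Up to a common translation, $y'$ differs from $x$ by a bounded amount.

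Each repetition of Steps 1 and 2 thus lowers $r$ by at least $1/D$ and increases the size by a bounded amount. After at most $nD$ repetitions we reach $r=0$.

\emph{Step 3.} Apply (a) to $\fl$. The resulting characters are permuted transitively by $\exp\fw_0$, so after conjugating the datum we may assume that the character is $\psi_\Gamma$. Finally apply (b) to $H_0$, conjugate the Borel subgroup to one containing $T_0$, and apply (a) to $T_0$.
\end{proof}

\subsection{Kac--Moody modules}

\begin{lem}\label{l:verma}
Let $\kappa$ be irrational and $(Q,\chi)$ a type. Let $P=\Ind_\fq^{\hfg_\kappa}\chi$. Then $H^i(\fq_+,P\otimes\psi_{-\Gamma})=0$ for $i\geq N!$.
\end{lem}

\begin{proof}
Give an element $X\in\fg^\rho$ of degree $d$ the \emph{weight} $d-\rho/2$, and replace the generator $X$ of $\hfg_\kappa$ by $X-\psi_\Gamma(X)$. Give the central element weight zero. By \eqref{eq:ultra}, weights define a decreasing Lie algebra filtration, and
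\[
\gr\hfg_\kappa=\hfh\ltimes\fw.
\]
Here $\fw=\bigoplus_{\rho>0}\fg^\rho$ has the nondegenerate Heisenberg bracket $\psi_\Gamma([X,Y])$ between elements of opposite weights.

The induced filtration on the continuous cochain complex of $\fq_+$ is exhaustive. Its weights form a discrete set of non-positive numbers. It therefore suffices to prove the vanishing for $H^i(\gr\fq_+,\gr P)$.

By the PBW theorem, $\gr P=\mathrm{Fock}\otimes M$. The first factor is the Fock module of $\fw$ for the Lagrangian $\fl\oplus\fw_{+}$, where $\fw_+$ is the part of positive weight. The algebra $\hfh$ acts on it by quadratic expressions, with level $-\frac12\on{tr}_{\fg/\fh}$. Hence $M$ is a Verma module over $\hfh$, of level $\kappa$ on each factor $\mathfrak{gl}_m(F_j)$. The cohomology of $\fl\oplus\fw_+$ with coefficients in the Fock module is $k$, in degree zero. So we are reduced to $H^i(\fn_H,M)$.

As $\kappa$ is irrational, each finite root underlies at most one integral affine root. The integral Weyl group thus has order at most $N!$. By \cite{KK}, the Verma modules with highest weights in the dot orbit of that of $M$ have finite length, and the highest weights of their constituents lie in this orbit. Dual Verma modules have no higher $\fn_H$-cohomology. Each simple module embeds in a dual Verma module, and the quotient has lower constituents. Induction along the orbit gives the lemma.
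\end{proof}

\begin{proof}[Proof of Theorem \ref{t:complete}(i)]
The category $(\cK_{\kappa,k}^{Q,\chi})^{\leq0}$ is built from the modules $P$ of Lemma \ref{l:verma}, with $\chi$ shifted by characters of $T_0$. Suppose the type has bounded size. Choose a bounded $m\geq n$ such that $K_m\subset Q$ and $\chi$ is trivial on $K_m$. By Shapiro's lemma, $H^*(\fk_m,P)$ is the $\fq_+$-cohomology of a module filtered by copies of $P\otimes\psi_{-\Gamma}$. So it vanishes in degrees $\geq N!$. Hence $H^i(\fk_n,P)=0$ for $i\geq N!+\dim K_n/K_m$. By Proposition \ref{p:devissage}, $\fk_n$-cohomology has bounded amplitude on $\cK_\kappa^{K_n}$.

Now let $\cC$ be one of the categories in (i). It has a compact generator $P_0$, namely $\Ind_{\on{Lie}U}^{\hfg_\kappa}\psi$ or a tensor product of such modules, and $\cC^{\leq0}$ is built from $P_0$. We have just seen that $\Hom(P_0,P_0)$ is bounded. So $P_0$, and with it every compact object, has finite cohomological dimension.

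Conversely, suppose $\Hom(P_0,Y)$ lies in degrees $\leq0$. The underlying complex of $Y$ is built from $\Hom(P_0,Y)$, because the regular representation of a pro-unipotent group is filtered by trivial ones. Hence $Y\in\cC^{\leq0}$. Thus $\Hom(P_0,-)$ is conservative, commutes with limits, and both preserves and detects connectivity up to a constant. Left completeness follows from that of complexes of vector spaces.
\end{proof}

\subsection{D-modules on the loop group}

\begin{lem}\label{l:support}
Let $\kappa$ be irrational. Suppose $\cF\in\cA_{\kappa,k}$ is equivariant for a type $(Q,\chi)$ on the left and a type $(Q',\chi')$ on the right. Then the $!$-fibres of $\cF$ at field-valued points vanish outside at most $N!$ double cosets $QwQ'$.
\end{lem}

\begin{proof}
We normalise signs so that a nonzero fibre at $g$ forces the character sheaves $\chi$ and $g\chi'g^{-1}$ to agree on $Q\cap gQ'g^{-1}$. In particular, the cosets $\Gamma+\fq_+^\perp$ and $g(\Gamma'+\fq_+'^\perp)g^{-1}$ meet.

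The lattice $\fq\cap\fh^\perp$ is Lagrangian for $\psi_\Gamma([X,Y])$. Therefore
\[
\fq_+^\perp=\fI_H\oplus[\Gamma,\fq\cap\fh^\perp].
\]
Conjugating an element of $\Gamma+\fq_+^\perp$ by $\exp Y$, with $Y\in\fq\cap\fh^\perp$, removes its component $[\Gamma,Y]$. By \eqref{eq:ultra}, it creates a new component $[\Gamma,Y']$ in which the lowest weight of $Y'$ is higher than that of $Y$. By successive approximation, every element of $\Gamma+\fq_+^\perp$ is $Q$-conjugate to an element of $\Gamma+\fI_H$.

Changing $g$ within $QgQ'$, we may thus assume that $\Gamma+Z=g(\Gamma'+Z')g^{-1}$ with $Z\in\fI_H$ and $Z'\in\fI_{H'}$. The eigenvalues of $Z$ have no poles. So $\Gamma$ acts on each generalised eigenspace of $\Gamma+Z$ by the polar part of the eigenvalue, and likewise for $\Gamma'$. It follows that $g\Gamma'g^{-1}=\Gamma$. By the Bruhat decomposition of $H$, we may further assume that $g$ is a monomial map
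\[
w:v'_j\mapsto t^{n_j/e'_j}v_{\pi(j)},\qquad n_j\in\bZ,
\]
for a bijection $\pi$ between the index sets.

Now $wT_0'w^{-1}=T_0$, so $\chi$ and $w\chi'w^{-1}$ agree on $\on{Lie}T_0$ modulo integral weights. In the determinant extension, the commutator of $t^{1/e'_j}\in F_j'^\times$ with a scalar $z\in k^\times\subset F_j'^\times$ is $z^{\pm1}$. For fixed $\pi$, the condition therefore determines each $\kappa n_j$ modulo $\bQ$. As $\kappa$ is irrational, it determines each $n_j$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:complete}(ii)]
Put $\cH=\cA_\kappa^{K_n\times K_n}$. Let $j_u$ denote the inclusion of an Iwahori double coset. It is affine, so $j_{u*}$ is t-exact.

Suppose $\cF$ lies in degrees $\leq0$ and $j_u^!\cF\neq0$ for at most $m$ values of $u$. We claim that every $j_u^!\cF$ lies in degrees $\leq m$. Indeed, a maximal such $u$ gives a stratum which is open in the support of $\cF$. So $j_u^!\cF$ lies in degrees $\leq0$. The fibre of $\cF\to j_{u*}j_u^!\cF$ lies in degrees $\leq1$ and involves only the other $m-1$ strata. The claim follows by induction.

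For types of bounded size, a double coset $QwQ'$ meets a bounded number of Iwahori double cosets. Apply Proposition \ref{p:devissage} on the left and then on the right, and use Lemma \ref{l:support}. We find a constant $c$ such that every $j_u^!$ sends $\cH^{\leq0}$ to degrees $\leq c$. Hence, for every finite union $Z$ of Schubert varieties, the functor $i_Z^!:\cH\to\cH_Z$ has amplitude in $[0,c]$.

We have $\cH=\lim_Z\cH_Z$ and $\cF=\on{colim}_Zi_{Z*}i_Z^!\cF$. Each $\cH_Z$ is left complete, since $Z/K_n$ has finite type. It follows that $\cH$ has no nonzero infinitely connective objects. If $\cF$ is the limit of a Postnikov tower $(\cF_m)$, then applying the functors $i_Z^!$ shows that the fibre of $\cF\to\cF_m$ lies in degrees $\leq c-m$. So $\cH$ is left complete.
\end{proof}

\section{Factorisation algebras as kernels}\label{s:fact}

In this section, we attach to a factorisation algebra with two commuting symmetries a functor between $2$-categories of representations. We compute the composite of two such functors. We then use Theorem \ref{t:complete} to compare the resulting categories with modules over vertex algebras. All levels are irrational.

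\subsection{Recollections on factorisation modules}\label{ss:recoll}
We use unital factorisation categories on $X=\mathbb{A}^1$ and their module categories at the origin, as in \cite[Appendices B and C]{GLC} and \cite{CFGY}. A factorisation category $\cD$ provides a category $\cD_I$ over $X^I$ for each finite set $I$; its fibre at the origin is $\cD_0$. A module category $\cN$ provides categories $\cN_I$ over $X^I$, where $I$ now indexes points in addition to the origin. The categories $\cK_\kappa$, $\cW_\kappa$ and $\cP_\kappa=\Whit(\cK_\kappa)$ are fibres of factorisation categories, which we denote by the same letters.

For a factorisation algebra $B$ in $\cD$, we write $B\md(\cN)$ for its unital factorisation modules in $\cN$. By definition, this is a limit of restrictions of the $\cN_I$ to open subsets, and of diagram categories in these. For a vertex superalgebra $B$, we write $B\md$ for factorisation modules in vector spaces. Let $V^\kappa$ and $W^\kappa$ be the affine vertex algebra and the principal $W$-algebra of $\fg$. Let $\bF$ be the superalgebra of $N$ pairs of charged free fermions.

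We need the following known facts.

\smallskip
\noindent\textbf{(F1)} (\cite[\S7]{FrG}, \cite{GLC}.) Non-unital factorisation modules are the same as modules, supported at the origin, over the associated chiral Lie algebra. Unital modules form a full subcategory of these, and a unital module over the unit algebra is just an object of $\cN_\emptyset$. In particular, the category of $B$-modules with underlying object in a full subcategory $\cS\subset\cN_\emptyset$ depends only on the complexes of \emph{operations}
\begin{equation}\label{eq:ops}
\Hom_{\cN_I}\big(j_*(B^{\boxtimes I}\boxtimes P),\,i_*P'\big),\qquad P,P'\in\cS,
\end{equation}
and their compositions. Here $i$ is the inclusion of the origin in $X^I$, and $j$ is the inclusion of the locus of distinct nonzero points. Similarly, factorisation algebras are the same as chiral Lie algebras.

\smallskip
\noindent\textbf{(F2)} (\cite{GLC}, \cite[Appendix C]{CFGY}.) For a vertex superalgebra $B$, the category $B\md$ is left complete, and its heart is the usual category of $B$-modules. For a homomorphism $V\to B$, one has $B\md=B\md(V\md)$.

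\smallskip
\noindent\textbf{(F3)} (\cite{R1}, \cite[\S4 and Appendix D]{GLC}.) Over every $X^I$, the natural functors
\[
\cK_\kappa\to V^\kappa\md,\qquad\cP_\kappa\to W^\kappa\md,\qquad\on{IndCoh}^*(LG)\to\cO(L^+G)\md
\]
are t-exact and are equivalences on bounded below objects. The first is a case of the description of modules over the chiral envelope of a Lie-$*$ algebra. For $\bF$, that description identifies $\bF\md$ with the derived category of smooth Clifford modules, that is, with super vector spaces.

\smallskip
\noindent\textbf{(F4)} (\cite[Theorems 2.7.1 and 5.1.1]{R1}.) Functorially in $\cC$, the category $\Whit(\cC)$ is the colimit of full subcategories $\Whit^{\leq m}(\cC)\simeq\cC^{U_m,\psi}$, $m\geq1$. Here $U_m$ is pro-unipotent and contains a congruence subgroup, and the inclusions have continuous right adjoints. For $\cC=\cK_\kappa$, the inclusions are t-exact up to a shift. We write $\cP^{\leq m}_\kappa=\Whit^{\leq m}(\cK_\kappa)$.

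\subsection{Two lemmas on modules}
The first lemma is a form of the adjunction test of \cite{GLC,CFGY}.

\begin{lem}\label{l:test}
Let $\Phi:\cD\to\cD'$ be a unital factorisation functor and $\Phi:\cN\to\cN'$ a compatible functor of module categories. Suppose every $\Phi_I:\cN_I\to\cN'_I$ has a continuous right adjoint, and $\Phi_\emptyset$ is an equivalence. Then $B\md(\cN)\simeq\Phi(B)\md(\cN')$.
\end{lem}

\begin{proof}
The continuous right adjoint $\Phi^R$ is linear over D-modules on $X^I$, so it commutes with $i_*$. Thus $\Phi^R\Phi\, i_*P'=i_*P'$, and $\Phi$ is an isomorphism on the complexes \eqref{eq:ops}.
\end{proof}

\begin{lem}\label{l:kunneth}
For $s=1,2$, let $B_s$ be an algebra in $\cD_s$ and let $\cN_s$ be a module category over $\cD_s$. Suppose the categories $\cN_{1,I}$ are dualisable, and the functors inserting the unit in $\cN_1$ and $\cN_2$ have continuous right adjoints. Then
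\[
B_1\md\big(\cN_1\otimes B_2\md(\cN_2)\big)\simeq(B_1\otimes B_2)\md(\cN_1\otimes\cN_2).
\]
\end{lem}

\begin{proof}
Let $\mathsf{D}_s$ be the category of sections of $\cD_s$ over the Ran space, with the empty set allowed. The algebra $B_s$ defines a coalgebra $\mathsf{B}_s\in\mathsf{D}_s$ for the chiral tensor product.

Regard the square of the Ran space as the space of configurations of points of two colours. Then $\mathsf{D}_1\otimes\mathsf{D}_2$ has two tensor products. The first, $\otimes'$, is the product of the two chiral ones; it keeps apart only points of the same colour. The second, $\otimes''$, keeps apart all points of the two factors. Both are pro-nilpotent away from the empty configuration, so Koszul duality \cite{FrG} applies to both. There is a natural map $\otimes'\to\otimes''$. Hence $\mathsf{B}=\mathsf{B}_1\boxtimes\mathsf{B}_2$ is a coalgebra for both.

We first ignore unitality. Tensoring with $\cN_{1,I}$ commutes with the limit defining $B_2$-modules. So an object of the left side is an object $P$ at the origin with commuting actions of the two chiral Lie algebras. Equivalently, $P$ is a module over the $\otimes'$-cobar construction of $\mathsf{B}$. Such a structure is a twisting morphism, that is, a Maurer--Cartan element of the convolution algebra $\Hom(\mathsf{B},\underline{\End}\,P)$. Morphisms of modules are computed by the corresponding twists of $\Hom(\mathsf{B},\underline{\Hom}(P,P'))$.

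Since $P$ sits at the origin, $Y\otimes'P=Y\otimes''P$ for every $Y$. The inner Homs $\underline{\Hom}(P,P')$ are therefore the same for the two products, and their $\otimes'$-composition factors through their $\otimes''$-composition. So the two convolution products coincide, and we may replace $\otimes'$ by $\otimes''$.

Now insert units and forget the colours. This functor is monoidal from $\otimes''$ to the chiral product for $\cD_1\otimes\cD_2$. On module categories, it is the identity at the origin. It has a continuous right adjoint, by our hypothesis and the pseudo-properness of the union map. As in Lemma \ref{l:test}, it does not change the category of modules. It sends $\mathsf{B}$ to the non-unital factorisation algebra
\[
(B_1\otimes\one)\oplus(\one\otimes B_2)\oplus(B_1\otimes B_2).
\]
This is the augmentation ideal of $B_1^+\otimes B_2^+$, where $B_s^+\simeq\one\times B_s$ is obtained by adjoining a unit. The modules on which both $B_s$ act unitally are the modules over the factor $B_1\otimes B_2$.
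\end{proof}

The same proof applies to modules at several variable points. It follows that (F3) holds for tensor products of categories $\cK$ and $\cP$, and that
\begin{equation}\label{eq:fermion}
(B\otimes\bF)\md\simeq B\md
\end{equation}
for every vertex superalgebra $B$.

\subsection{Kernels}
Let $\cD$ be a factorisation category with an action of $LG$ and an $L^+G$-equivariant unit. Over $X^I$, consider the arc group of the formal neighbourhood of the moving points together with the origin. Let $K_{n,I}$ be its subgroup of elements congruent to $1$ modulo $t^n$. Following \cite{CFGY}, put
\[
\cD^\circ_I=\on{colim}_n(\cD_{I\sqcup0})^{K_{n,I}}.
\]
Equivalently, $\cD^\circ_I$ is the tensor product, over the loop group, of $\cD_{I\sqcup0}$ with D-modules on the Beilinson--Drinfeld Grassmannian with full level structure at the origin. Thus $\cD^\circ$ is a module category over $\cD^{L^+G}$, with fibre $\cD_0$, and the loop group at the origin acts on it. By Lemma \ref{l:test}, modules in $\cD^\circ$ are the same as modules in $\cD$. The same construction applies to several copies of $G$.

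A \emph{kernel} from level $\kappa$ to level $\kappa'$ is a factorisation algebra $B$ in $\cD^{L^+G\times L^+G}$, where $\cD$ is a tensor product of categories $\cK$, $\cW$ and $\cP$ on which $LG\times LG$ acts at levels $(\kappa',-\kappa)$. We allow one of the two groups to be absent. For such $\cD$, the categories $\cD_I^\circ$ are dualisable, and insertion of the unit has a continuous right adjoint. Define
\[
[B]=B\md(\cD^\circ),\qquad T_B(\cC)=B\md(\cD^\circ\otimes\cC)^{LG}.
\]
Then $T_B$ is a functor of $2$-categories $\Rep_\kappa\to\Rep_{\kappa'}$. For example, the unit $\one_\cW$ of $\cW$ is a kernel with $[\one_\cW]=\cW$.

Let $B_1$ and $B_2$ be composable kernels, and suppose the middle group acts on a factor $\cK$ in one of them and on a factor $\cW$ in the other. We define $B_1\circ B_2$ to be the image of $B_1\otimes B_2$ in the factorisation category of coinvariants $(\cD_1\otimes\cD_2)_{LG}$. In this category, the two middle factors are replaced by $\cP$.

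\begin{prop}\label{p:kernels}
\begin{enumerate}
\item[(i)] The functor $T_B$ preserves limits and pro-dualisability.
\item[(ii)] The natural functor $([B]\otimes\cC)^{LG}\to T_B(\cC)$ is an equivalence if $\cC$ is dualisable. If $[B]$ is dualisable, it is an equivalence for all pro-dualisable $\cC$.
\item[(iii)] $T_{B_1}\circ T_{B_2}\simeq T_{B_1\circ B_2}$.
\end{enumerate}
\end{prop}

\begin{proof}
Tensoring with a dualisable category commutes with limits. This shows that $T_B$ preserves limits, and gives the first claim of (ii). For dualisable $\cC$, the definition presents $T_B(\cC)$ as a limit of dualisable representations; this proves (i). If $[B]$ is dualisable, both sides of (ii) preserve limits in $\cC$, which gives the second claim.

For (iii), put $\cD=\cD_1\otimes\cD_2$. Lemma \ref{l:kunneth} expresses $T_{B_1}T_{B_2}(\cC)$ through $(B_1\otimes B_2)$-modules in $(\cD_1^\circ\otimes\cD_2^\circ)_{LG}\otimes\cC$, where the coinvariants are for the middle loop group at the origin. Consider the functors
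\[
(\cD_1^\circ\otimes\cD_2^\circ)_{LG}\longrightarrow(\cD^\circ)_{LG}\longrightarrow(\cD_{LG})^\circ.
\]
Both are equivalences at the origin. The first restricts equivariance to the diagonal middle group, so it has a continuous right adjoint. The source and the target of the second both receive a functor from the invariants of the middle arc group. These two functors have continuous and conservative right adjoints, because the affine Grassmannian and the Beilinson--Drinfeld Grassmannian are ind-proper. Hence the second functor has a continuous right adjoint as well. These properties survive tensoring with $\cC$, and Lemma \ref{l:test} applies.
\end{proof}

\subsection{Comparison with modules over vertex algebras}

\begin{lem}\label{l:absolute}
Let $\cD$ be a tensor product of categories $\cK$ and $\cP$. Let $\cS\subset\cD_0$ be a corresponding tensor product of subcategories $\cK^{K_n}$ and $\cP^{\leq m}$. Let $B$ be an algebra in the heart of $\cD$, regarded also as a vertex superalgebra. Then $B\md(\cD)\to B\md$ is fully faithful on modules with underlying object in $\cS$. The image of these consists of the modules whose cohomology lies in $\cS$.
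\end{lem}

\begin{proof}
Let $V$ be the vertex algebra underlying the unit of $\cD$. By (F3), $V\md$ is the left completion of $\cD$ over every $X^I$. By Theorem \ref{t:complete}(i) and (F4), the category $\cS$ is left complete. So it embeds in $V\md$ as the objects with cohomology in $\cS$.

By (F1) and (F2), it remains to show that left completion does not change the complexes \eqref{eq:ops}. For this, it suffices to show that $i_*P'$ is the limit of its truncations in $\cD_{I\sqcup0}$ for $P'\in\cS$.

The category $\cD_{I\sqcup0}$ is generated by objects induced from compact objects $C$ of the underlying $\cO_{X^I}$-linear category. In that category, $i_*P'$ is filtered by copies of the coherent direct image of $P'$. So Hom from such a generator to $i_*P'$ is built from a fixed shift of $\Hom(i^*C,P')$. The object $i^*C$ is compact, and hence lies in some larger subcategory of the same form as $\cS$. By Theorem \ref{t:complete}(i), it has finite cohomological dimension there. Thus Hom from the generator commutes with the limit of the truncations of $i_*P'$, as required.
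\end{proof}

Let $\bD^\kappa$ be the algebra of chiral differential operators on $G$. It is induced from the $\fg\llb t\rrb$-module $\cO(L^+G)$, and it contains $V^\kappa\otimes V^{-\kappa}$. By \cite{AG}, global sections identify the heart of $\cA_\kappa$ with the abelian category of $\bD^\kappa$-modules.

\begin{lem}\label{l:cdo}
Global sections identify $\cA_\kappa^{K_n\times K_n}$ with the full subcategory of $\bD^\kappa\md$ consisting of objects with $K_n\times K_n$-integrable cohomology.
\end{lem}

\begin{proof}
By Theorem \ref{t:complete}(ii), we need only consider bounded below objects. It is enough to prove the version with equivariance on the right only.

Consider the induction functor $\on{Rep}(K_n)\to\cK_{-\kappa}^{K_n}$ and the forgetful functor from $\on{Rep}(K_n)$ to vector spaces. They extend over all $X^I$ with continuous right adjoints, so they give adjunctions between categories of factorisation modules. By the Barr--Beck theorem, $\bD^\kappa\md(\cK_{-\kappa}^{K_n})$ is monadic over $\cO(L^+G)\md(\on{Rep}K_n)$, and the monad is induction. The bounded below part of the latter category is comonadic over that of $\cO(L^+G)\md$, and the comonad is tensoring with $\cO(K_n)$.

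The same monad recovers twisted D-modules on $LG/K_n$ from ind-coherent sheaves on $LG/K_n$. The same comonad recovers the latter from $\on{IndCoh}^*(LG)$. Global sections intertwine these constructions, so the claim follows from (F3).
\end{proof}

Finally, we record that the actions which concern us are determined by abelian categories.

\begin{lem}\label{l:rigid}
Let $\cC$ be $\cK_\kappa$ with its action of $LG$, or $\cA_\kappa$ with its action of $LG\times LG$. Consider a second action, at the same level, compatible with the t-structure. Suppose that on the heart the two actions agree, for loops with coefficients in any ring and including their trivialisations on the formal group. Then they are isomorphic.
\end{lem}

\begin{proof}
An action is recorded by the t-exact twisting functors $\cC\to\cC\otimes\on{QCoh}(S)$, for affine schemes $S$ mapping to the group, together with their compatibilities and their trivialisations on the formal group. The category $\cC$ is compactly generated by objects of its heart, and its bounded part is the bounded derived category of its heart. So restriction to the heart is fully faithful on t-exact functors out of $\cC$, and the mapping spaces between such functors are discrete. All the data are therefore determined on the heart.
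\end{proof}

\section{The kernel and its inverse}\label{s:kernel}

Fix irrational $a$ and $b$ with $1/a+1/b=1$; equivalently, $(a-1)(b-1)=1$. The letters $\lambda,\mu,\nu$ denote dominant weights of $G$, and $|\lambda|$ is the sum of the entries of $\lambda$.

\subsection{Recollections on $W$-algebras}
The DG category $\KL_b=\cK_b^{L^+G}$ is semisimple, and its simple objects are the Weyl modules $\bV^b_\lambda$. By \cite{G1}, the Whittaker category $\cW_{-b}^{L^+G}$ of the affine Grassmannian is semisimple as well. Its simple objects $\cF_\mu$ are indexed by dominant coweights.

The image of $\bV^b_\lambda\otimes\cF_\mu$ in $\cP_b$ is the Drinfeld--Sokolov reduction of $\bV^b_\lambda$ twisted by $\mu$, which is denoted by $T^b_{\lambda,\mu}$. Arakawa and Frenkel \cite{AF} proved that it lies in degree zero and is the simple $W^b$-module of highest weight $\lambda-b\mu$. These modules are pairwise non-isomorphic. Under Feigin--Frenkel duality $W^{1/b}\simeq W^b$, one has $T^{1/b}_{\mu,\lambda}\simeq T^b_{\lambda,\mu}$.

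The fermions $\bF$ carry $\fg$-currents for the form $\on{tr}$, so $V^a$ maps diagonally to $V^{a-1}\otimes\bF$. By \cite[Main Theorems 2 and 3]{ACL}, its commutant is $W^b$, and
\begin{equation}\label{eq:coset}
\bV^{a-1}_\mu\otimes\bF\simeq\bigoplus_\lambda\bV^a_\lambda\otimes T^b_{\lambda,\mu}.
\end{equation}
The cited results are stated for $\mathfrak{sl}_N$. To include the centre, let $J$ and $J'$ be the currents of the identity matrix in $V^{a-1}$ and $\bF$. Then $J'-J/(a-1)$ commutes with $J+J'$ and has norm $Nb$. Its charge on the summand indexed by $\lambda$ is $|\lambda|-b|\mu|$, as required.

Replacing $a$ by $1-a$ replaces $b$ by $1/b$. So \eqref{eq:coset} gives two extensions involving the same $W$-algebra:
\begin{equation}\label{eq:two}
V^{a-1}\otimes\bF\simeq\bigoplus_\lambda\bV^a_\lambda\otimes T^b_{\lambda,0},\qquad
V^{-a}\otimes\bF\simeq\bigoplus_\mu T^b_{0,\mu}\otimes\bV^{1-a}_\mu.
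\end{equation}

\subsection{Construction of the kernels}
Pairing with the units gives factorisation functors
\[
\KL_b\to\cP_b,\quad\bV^b_\lambda\mapsto T^b_{\lambda,0},\qquad\qquad
\cW^{L^+G}_{-b}\to\cP_b,\quad\cF_\mu\mapsto T^b_{0,\mu}.
\]
Let $h$ be either of them, tensored with the identity of $\KL_c$ for an irrational $c$. For the first functor, the next lemma is closely related to the tensor equivalences of \cite{CDN,AL}.

\begin{lem}\label{l:lift}
Let $S_1,\dots,S_m,S$ be direct sums of simple objects in the source of $h$. The complex of chiral operations $\Hom(j_*j^*(S_1\boxtimes\dots\boxtimes S_m),\Delta_*S)$ lies in degrees $\geq0$, and $h$ is bijective on its zeroth cohomology. Consequently, a unital algebra structure on $h(S)$ lifts uniquely to $S$.
\end{lem}

\begin{proof}
The functor $h$ is a composite of an insertion of the unit, a restriction of equivariance, and the projection from $L^+G$-invariants to $LG$-coinvariants. Each has a continuous right adjoint over every $X^I$. So the complex of operations from the $h(S_i)$ to $h(S)$ equals the complex of operations from the $S_i$ to $h^Rh(S)$.

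The source of $h$ is semisimple, and $h$ sends its simple objects to distinct simple modules. Hence $h^Rh(S)$ is the direct sum of $S$ and of simple objects placed in positive degrees. The complex of operations to $S$ is thus a summand of a complex of operations between modules in the heart, so it lies in degrees $\geq0$. This holds for every $S$. Therefore the other summands of $h^Rh(S)$ contribute nothing in degree zero. The last claim follows from (F1).
\end{proof}

Applying the lemma to \eqref{eq:two}, we obtain two kernels
\[
A=\bigoplus_\lambda\bV^a_\lambda\otimes\bV^b_\lambda\ \in\ \KL_a\otimes\KL_b,\qquad
R=\bigoplus_\mu\cF_\mu\otimes\bV^{1-a}_\mu\ \in\ \cW^{L^+G}_{-b}\otimes\KL_{1-a}.
\]
The parities of the summands are $|\lambda|$ and $|\mu|$. By uniqueness, both algebras are translation equivariant. By construction,
\[
A\circ\one_\cW\simeq V^{a-1}\otimes\bF.
\]
The construction of $A$ favoured one of the two levels, but the result does not.

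\begin{lem}\label{l:symmetry}
We have $\one_\cW\circ A\simeq V^{b-1}\otimes\bF$. The resulting embedding of $W^a\otimes V^b$ is diagonal on $V^b$, and it satisfies \eqref{eq:coset} with $a$ and $b$ exchanged.
\end{lem}

\begin{proof}
Put $A'=\one_\cW\circ A=\bigoplus_\lambda T^a_{\lambda,0}\otimes\bV^b_\lambda$. By \eqref{eq:coset}, it is isomorphic to $V^{b-1}\otimes\bF$ as a module over $W^a\otimes V^b$. So it is graded by $\frac12\bZ_{\geq0}$, with $A'_0=\bC$. The space $A'_{1/2}$ is odd, and is the sum of the standard representation and its dual.

The component of the product of $A$ which pairs the standard summand with its dual into the vacuum summand is nonzero, since it is nonzero in $V^{a-1}\otimes\bF$. By Lemma \ref{l:lift}, it remains nonzero in $A'$. As the summands are simple, it gives a nondegenerate pairing on $A'_{1/2}$. This space therefore generates a copy of $\bF$. Hence $A'=C\otimes\bF$, where $C$ is the commutant of $\bF$. Subtracting the fermionic currents from those of $V^b$ gives a map $V^{b-1}\to C$. It is injective because $V^{b-1}$ is simple, and bijective by comparison of graded dimensions.

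We now have two conformal identifications of the commutant of $V^b$ with $W^a$: ours and that of \cite{ACL}. They differ by an automorphism fixing every $T^a_{\lambda,0}$. The highest weights of these modules are Zariski dense, so the automorphism acts trivially on the Zhu algebra. It therefore fixes every $T^a_{\lambda,\mu}$.
\end{proof}

\subsection{The composite kernel}

\begin{prop}\label{p:composite}
There is an isomorphism of vertex superalgebras $A\circ R\simeq\bD^{a-1}\otimes\bF$. It is the identity on $V^{a-1}\otimes\bF$, and on $V^{1-a}$ it is induced by an automorphism of $G$.
\end{prop}

\begin{proof}
We have
\[
A\circ R=\bigoplus_{\lambda,\mu}\bV^a_\lambda\otimes T^b_{\lambda,\mu}\otimes\bV^{1-a}_\mu.
\]
This lies in the heart, so it is a vertex superalgebra. Its parts with $\mu=0$ and with $\lambda=0$ are the two algebras \eqref{eq:two}. Using the fermions in the first of these, write $A\circ R=E\otimes\bF$, with $E\supset V^{a-1}\otimes V^{1-a}$.

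The algebra $E$ is integrable for $L^+G\times L^+G$, so it is a sum of modules $\bV^{a-1}_\nu\otimes\bV^{1-a}_\mu$. By \eqref{eq:coset}, such a summand contributes $T^b_{0,\nu}\otimes\bV^{1-a}_\mu$ to the part with $\lambda=0$, in fermionic charge $-|\nu|$. Comparing with \eqref{eq:two}, we find that $E$ is purely even and
\[
E=\bigoplus_\mu\bV^{a-1}_\mu\otimes\bV^{1-a}_\mu.
\]
The same comparison shows that the translation operator of $E$ is the Sugawara operator $L_{-1}$. It also shows that $E$ is simple. Indeed, a nonzero ideal of $E$ gives a nonzero ideal of the simple algebra $V^{-a}\otimes\bF$, and so contains the vacuum.

The two levels are opposite, so the lowest conformal weights cancel. Thus $E$ is graded by $\bZ_{\geq0}$, and $E_0=\bigoplus_\mu V_\mu\otimes V_\mu$ is a commutative algebra with an action of $G\times G$. Here $V_\mu$ is the simple $G$-module of highest weight $\mu$.

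The algebra $E$ is simple, and is strongly generated by $E_0$ and the currents. Hence $E_0$ has no proper nonzero $G\times G$-stable ideal. Since $E_0^{G\times1}=\bC$, the sum of all proper $G\times1$-stable ideals is proper. This sum is stable under $G\times G$, so it is zero. As $E_0$ has countable dimension, it has a $\bC$-point. The orbit map of this point gives a $G\times1$-equivariant homomorphism $E_0\to\cO(G)$. By what we have just shown it is injective, and by the Peter--Weyl theorem it is bijective.

Fields of weight zero commute with each other and are primary for the currents. So the inverse isomorphism and the currents of $V^{a-1}$ define a homomorphism $\bD^{a-1}\to E$. The algebra $\bD^{a-1}$ is simple and decomposes as $\bigoplus_\mu\bV^{a-1}_\mu\otimes\bV^{1-a}_{\mu^*}$, cf.\ \cite{AG,Zhu}. Comparing graded multiplicities, we see that the homomorphism is bijective.

On both sides, the commutant of $V^{a-1}$ is $V^{1-a}$. The induced automorphism of $\fg$ permutes the modules $V_\mu$, so it comes from an automorphism of $G$.
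\end{proof}

We now pass from algebras to categories.

\begin{prop}\label{p:categories}
\begin{enumerate}
\item[(i)] $[A\circ\one_\cW]\simeq\cK_{a-1}$ as representations of $LG$.
\item[(ii)] $[A\circ R]\simeq\cA_{a-1}$ as representations of $LG\times LG$, after twisting the second action by an automorphism of $G$.
\end{enumerate}
\end{prop}

\begin{proof}
Fix $n$. By Proposition \ref{p:kernels}, we have $[A\circ\one_\cW]^{K_n}=\Whit([A]^{K_n})$. Here $K_n$ acts through the first factor, and $\Whit$ refers to the second. By (F4), this category is the colimit of full subcategories $\cZ_m$ whose objects lie over $\cK_a^{K_n}\otimes\cP_b^{\leq m}$.

By Lemma \ref{l:absolute} and \eqref{eq:fermion}, each $\cZ_m$ embeds fully faithfully in $V^{a-1}\md$. Its objects have $K_n$-integrable cohomology, since $\bF$ is integrable. By Theorem \ref{t:complete}(i), the objects with this property form the category $\cK_{a-1}^{K_n}$.

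Let $P_0$ be the compact generator of $\cK_{a-1}^{K_n}$. The module $P_0\otimes\bF$ lies in the heart of $[A\circ\one_\cW]^{K_n}$, so it is a filtered colimit of objects of the $\cZ_m$. By compactness, $P_0$ is a retract of an object in the image of some $\cZ_m$. Thus $\cZ_m\simeq\cK_{a-1}^{K_n}$ for all large $m$. We conclude that
\[
[A\circ\one_\cW]^{K_n}\simeq\cK_{a-1}^{K_n},
\]
and that this whole category lies over $\cK_a^{K_n}\otimes\cP_b^{\leq m}$ for one value of $m$.

Restriction of scalars maps $[A\circ R]^{K_n\times K_n}$ to $[A\circ\one_\cW]^{K_n}\otimes\cK_{1-a}^{K_n}$. Hence the former lies over $\cK_a^{K_n}\otimes\cP_b^{\leq m}\otimes\cK_{1-a}^{K_n}$. By Lemma \ref{l:absolute}, it is the category of objects of $(A\circ R)\md$ with $K_n\times K_n$-integrable cohomology. Proposition \ref{p:composite}, \eqref{eq:fermion} and Lemma \ref{l:cdo} identify this with $\cA_{a-1}^{K_n\times K_n}$.

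Passing to the colimit over $n$ gives t-exact equivalences in (i) and (ii). It remains to compare the actions. By the construction of $\cD^\circ$, a loop $g$ acts on a module in the heart of $[B]$ by twisting: the fields at a point $z$ are transformed by the Taylor expansion of $g$ at $z$. On $V^{a-1}\otimes\bF$ and $\bD^{a-1}\otimes\bF$, the first arc group acts diagonally. On modules over the first tensor factor, twisting is the standard action. On $\bF$-modules, it is the action through the graded determinant, which is our identification of the levels $a$ and $a-1$. Lemma \ref{l:rigid} completes the proof.
\end{proof}

\subsection{Proof of the main theorem}

\begin{proof}[Proof of Theorem \ref{t:main}]
Put $b=1-\kappa$ and $a=1+\ck$. Then $(a-1)(b-1)=1$. The kernel $A$ goes from level $\kappa-1$ to level $\ck+1$. By Proposition \ref{p:kernels}(i), it defines a functor of $2$-categories
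\[
\bL=T_A:\Rep_\kappa^\pd\to\Rep_{\ck}^\pd.
\]

By Proposition \ref{p:categories}(ii), the category $[A\circ R]$ is dualisable. By Proposition \ref{p:kernels}, for pro-dualisable $\cC$ we have
\[
T_AT_R(\cC)\simeq T_{A\circ R}(\cC)\simeq([A\circ R]\otimes\cC)^{LG}.
\]
The right side is $\cC$, twisted by an automorphism of $G$. These equivalences are compatible with tensoring by DG categories, so they are equivalences of functors of $2$-categories. Hence $\bL$ has a right inverse.

The proofs of Propositions \ref{p:composite} and \ref{p:categories} used only the decomposition of $A$ into Weyl modules, the isomorphism $A\circ\one_\cW\simeq V^{a-1}\otimes\bF$, and \eqref{eq:coset}. By Lemma \ref{l:symmetry}, they apply with the two sides of $A$ exchanged. This gives a kernel $R'$ in $\KL_{1-b}\otimes\cW_{-a}^{L^+G}$ such that $T_{R'}T_A$ is an equivalence on pro-dualisable representations. So $\bL$ also has a left inverse, and is an equivalence.

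By Proposition \ref{p:categories}(i),
\[
\bL(\cW_\kappa)\simeq[A\circ\one_\cW]\simeq\cK_{a-1}=\cK_{\ck}.
\]
Symmetrically, $[\one_\cW\circ A]\simeq\cK_{b-1}=\cK_{-\kappa}$. Using \eqref{eq:corep} and Proposition \ref{p:kernels}, we obtain for every pro-dualisable $\cC$
\[
\Fun_{LG}(\cW_{\ck},\bL\cC)\simeq T_{\one_\cW\circ A}(\cC)\simeq(\cK_{-\kappa}\otimes\cC)^{LG}\simeq\Fun_{LG}(\cK_\kappa,\cC)\simeq\Fun_{LG}(\bL\cK_\kappa,\bL\cC).
\]
The Yoneda lemma gives $\bL(\cK_\kappa)\simeq\cW_{\ck}$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{c:monoidal}]
Let $\mathcal{B}$ and $\mathcal{B}'$ be the two ordinary monoidal categories, and let $\mathsf{S}$ be the category of super vector spaces. Theorem \ref{t:main} gives an $\mathsf{S}$-linear monoidal equivalence $\mathcal{B}\otimes\mathsf{S}\simeq\mathcal{B}'\otimes\mathsf{S}$. Forgetting the parity is a monoidal functor $\mathsf{S}\to\mathrm{Vect}$. So the composite
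\[
\mathcal{B}\to\mathcal{B}\otimes\mathsf{S}\simeq\mathcal{B}'\otimes\mathsf{S}\to\mathcal{B}'
\]
is monoidal. It is the base change of the middle equivalence along $\mathsf{S}\to\mathrm{Vect}$, so it is an equivalence.
\end{proof}

\end{document}
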